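\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\def\eps{\varepsilon}
\def\Tr{\mathrm{Tr}}
\def\Ad{\mathrm{Ad}}
\def\ad{\mathrm{ad}}
\def\red{\mathrm{red}}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\B{\mathbb B}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\g{\mathfrak g}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\one{\mathbf 1}
\title[Long tensor products and large representations of Haar matrices]{The strong asymptotic freeness of long tensor products and of large representations of Haar matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

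\begin{document}
\begin{abstract}
We consider independent copies of a tensor product of $n$ independent $N\times N$ Haar matrices. We prove that they are strongly asymptotically free as long as $n\leq\exp(N^{o(1)})$, simultaneously for all subproducts and for their adjoint actions. Earlier results stopped below $n=N$, and the simultaneous statement is false for $n=e^{CN}$. It follows that a single layer of Haar gates on blocks of $O(\log\log m)$ qubits gives nearly optimal quantum expanders on $m$ qubits, and that this block size has the right order. The same method proves the strong asymptotic freeness of Haar elements of the classical compact groups in all irreducible representations of dimension between $2$ and $\exp(o(N^2))$, spin representations included. The proofs use neither high moments nor expansions in $1/N$.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

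\noindent Throughout, $K_N$ is one of the groups $\mathrm U(N)$, $\mathrm{SU}(N)$, $\mathrm{Spin}(N)$, $\mathrm{Sp}(N/2)$, with its usual action on $\C^N$. Representations of $\mathrm{SO}(N)$ are regarded as representations of $\mathrm{Spin}(N)$. We fix an integer $r\geq2$ and use the following vocabulary.

\begin{Def}~
\begin{enumerate}
\item Let $\F$ be the free group on $g_1,\dots,g_r$. The left translations $\mathbf u=(u_1,\dots,u_r)$ by the generators on $\ell^2(\F)$ are {\bf free Haar unitaries}. We denote by $\tau$ the canonical trace.
\item Let $P$ be a non commutative $*$-polynomial. An $r$-tuple $\mathbf V$ of unitary matrices is {\bf $(P,\eps)$-free} if, $\mathrm{tr}$ being the normalized trace,
$$\big|\mathrm{tr}\,P(\mathbf V)-\tau[P(\mathbf u)]\big|\leq\eps\quad\text{and}\quad\big|\,\|P(\mathbf V)\|-\|P(\mathbf u)\|\,\big|\leq\eps.$$
A sequence of tuples is {\bf strongly asymptotically free} if it is eventually $(P,\eps)$-free for all $P$ and $\eps>0$.
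\item Let $E=\C^N\oplus\overline{\C^N}$. The {\bf degree} of an irreducible representation of $K_N$ is the least $t$, possibly infinite, such that it occurs in $E^{\otimes t}$. The degree of an irreducible representation $\pi_1\otimes\dots\otimes\pi_n$ of $K_N^n$ is the sum of the degrees of its factors.
\end{enumerate}
\end{Def}

\noindent Building on the work of Haagerup and Thorbj\o rnsen \cite{HT} on Gaussian matrices, Collins and Male obtained the following.

\begin{Th}[\cite{CM} The strong asymptotic freeness of Haar matrices]
Independent Haar unitary, orthogonal or symplectic matrices are almost surely strongly asymptotically free.
\end{Th}

\noindent A Haar matrix of size $D$ has about $D^2$ random parameters. A central question since then has been whether far less random matrices behave in the same way, in particular the images of Haar elements of a compact group under a large irreducible representation (see \cite{BC1} and \cite[Section 2.2]{VH}). For $\mathrm U(N)$, Bordenave and Collins \cite{BC1} treated degrees up to $c\log N/\log\log N$. Magee and de la Salle \cite{MS} reached $N^{1/42-\eps}$ with the polynomial method of \cite{CGTV}. For tensor products of independent Haar matrices, one can regard all legs but one as matrix coefficients and use Fell's absorption principle. Coefficients of dimension $\exp(N^\alpha)$ were allowed in \cite{BC2}. The best results that we know in the literature are due to Chen, Garza-Vargas and van Handel.

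\begin{Th}[\cite{CGV} Larger representations and coefficients]\label{thm:CGV}
Haar elements of $\mathrm{SU}(N)$ are strongly asymptotically free in all nontrivial irreducible representations of dimension at most $\exp(N^{1/3-\eps})$. In the defining representation, norms still converge for polynomials with matrix coefficients of dimension $e^{o(N)}$.
\end{Th}

\noindent The second statement covers tensor products with $n=o(N/\log N)$ independent legs. Our main result allows exponentially more.

\begin{Th}[The strong asymptotic freeness of long tensor products]\label{MainTh}
For all $P$, $\eps>0$ and $d\geq1$ there is $\delta>0$ with the following property. Let $N$ be large, let $n\leq\exp(N^\delta)$, and let $U_1,\dots,U_r$ be independent Haar elements of $K_N^n$. With probability at least $1-\exp(-N^\delta)$, the tuple $(\pi(U_1),\dots,\pi(U_r))$ is $(P,\eps)$-free for every irreducible representation $\pi=\pi_1\otimes\dots\otimes\pi_n$ with $\dim\pi>1$ whose factors have degree at most $d$.
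\end{Th}

\noindent By Corollary \ref{cor:exp} below, no $\delta>1$ can work in general. For a single factor, the method gives the following improvement of the first half of Theorem \ref{thm:CGV}.

\begin{Th}[The strong asymptotic freeness in large representations]\label{thm:large}
For all $P$ and $\eps>0$ there is $\delta>0$ with the following property. Let $N$ be large and let $U_1,\dots,U_r$ be independent Haar elements of $K_N$. With probability at least $1-\exp(-N^\delta)$, the tuple $(\pi(U_1),\dots,\pi(U_r))$ is $(P,\eps)$-free for every irreducible representation $\pi$ with $1<\dim\pi\leq\exp(\delta N^2)$.
\end{Th}

\noindent The Borel--Cantelli lemma then gives almost sure strong asymptotic freeness, uniformly in $\pi$, when $n\leq\exp(N^{o(1)})$ and when $\dim\pi\leq\exp(o(N^2))$ respectively. We do not settle the case of all irreducible representations, nor that of a fixed group, and we do not determine the best $\delta$ in Theorem \ref{MainTh}.

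A moment method would need words of length about $\log\dim\pi$, which in Theorem \ref{MainTh} may exceed every power of $N$. We only use words of length $O(\log N)$. If outliers occur with non negligible probability, a Gibbs state provides an outlier vector that depends slowly on $(U_1,\dots,U_r)$. On such a vector a first order differential operator can read the first letter of a word, and a ping-pong argument excludes the outlier. This is enough for small degrees. For large degrees we argue by induction. We select two groups of tensor legs. If smaller representations have no outliers, an outlier vector must be partly $K_N^n$-invariant on one of the two groups, and this invariance restores the ping-pong argument.

Several ingredients have ancestors. The differential operator plays the role of Voiculescu's dual systems \cite{VOI}. The reduction to nonnegative coefficients through Haagerup's inequality appears in \cite{MS}. Lemma \ref{lem:gibbs} rests on the classical comparison between the Wigner--Yanase and Kubo--Mori metrics, and Lemma \ref{lem:halves} on an inequality going back to \cite{AY}.

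Section \ref{sec:app} contains applications. Theorems \ref{MainTh} and \ref{thm:large} are proved in Sections \ref{sec:proof} and \ref{sec:large}, and Corollary \ref{cor:exp} in Section \ref{sec:cor}. An estimate on almost commuting matrices is deferred to the appendix.

\section{Applications}\label{sec:app}

\subsection{Quantum expanders from one layer of small gates}

For $1\leq i\leq r$ let $V_i=U_{i,1}\otimes\dots\otimes U_{i,n}$, where the $U_{i,s}$ are independent Haar elements of $\mathrm U(N)$. Let $\lambda$ be the norm of the channel
$$\Phi(Y)=\frac1{2r}\sum_{i=1}^r\big(V_iYV_i^*+V_i^*YV_i\big)$$
on traceless matrices with the Hilbert--Schmidt norm. For $n=1$, Hastings \cite{HAS} showed that $\lambda$ tends to the asymptotically optimal value $\sqrt{2r-1}/r$.

\begin{Cor}\label{cor:exp}
For every $\eps\in(0,1)$ there are $\delta,C>0$ such that, with probability tending to one as $N\to\infty$,
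\begin{itemize}
\item $|\lambda-\sqrt{2r-1}/r|\leq\eps$ if $n\leq\exp(N^\delta)$,
\item $\lambda\geq1-\eps$ if $n\geq\exp(CN)$.
\end{itemize}
\end{Cor}

\noindent Take $N=2^k$, so that $V_i$ acts on $m=nk$ qubits by independent gates on blocks of $k$ qubits. The channel is nearly optimal when $k\geq C'\log\log m$, and has almost no gap when $k$ tends to infinity but $k\leq c'\log\log m$. A gate on $k$ qubits is a product of $2^{O(k)}$ nearest neighbour gates. We therefore get nearly optimal quantum expanders of depth $(\log m)^{O(1)}$ on a line of $m$ qubits, without ancillas. The exponent depends on $\eps$ and $r$.

\subsection{Norms of sums in large representations}

By \cite{AO,KES} and Theorem \ref{thm:large}, almost surely
\begin{equation}\label{eq:sums}
\Big\|\sum_{i=1}^r\pi(U_i)\Big\|\longrightarrow2\sqrt{r-1},\qquad\Big\|\sum_{i=1}^r\big(\pi(U_i)+\pi(U_i)^*\big)\Big\|\longrightarrow2\sqrt{2r-1},
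\end{equation}
uniformly in each of the following families.

\subsubsection{Fermions} One may take all exterior powers $\Lambda^k\C^N$ of $\mathrm U(N)$ with $0<k<N$, and the irreducible spin representations of $\mathrm{Spin}(N)$.

\subsubsection{Rotations of spheres} The spherical harmonics of degree $k$ on $S^{N-1}$ form a space of dimension at most $(k+1)^N$. So \eqref{eq:sums} holds for random rotations and $1\leq k\leq e^{o(N)}$. This is a high dimensional counterpart of questions raised in \cite{GJS}.

\subsubsection{Tensor product expanders} By \eqref{eq:dimdeg} below, one may take the orthogonal complement of the invariant vectors in $(\C^N\otimes\overline{\C^N})^{\otimes t}$ for all $t=o(N^2)$. Thus $r$ Haar unitaries form an asymptotically optimal tensor product expander \cite{HH} of each such order.

\section{Proof of Theorem \ref{MainTh}}\label{sec:proof}

\noindent Put $G=K_N^n$ and $U=(U_1,\dots,U_r)\in G^r$. We identify polynomials with elements $y=\sum y_ww$ of $\C[\F]$. We write $\pi(y)=\sum y_w\pi(w(U))$ and $|y|=\sum|y_w|w$, and denote by $\|y\|_\red$ the norm on $\ell^2(\F)$. For a set $\cS$ of representations, $\|y\|_\cS=\max_{\pi\in\cS}\|\pi(y)\|$. If $y$ is supported in the ball $\B_R$ of radius $R$, Haagerup's inequality \cite{HAA} gives
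\begin{equation}\label{eq:haa}
\|y\|_2\leq\|y\|_\red\leq(R+1)^{3/2}\|y\|_2.
\end{equation}
Three reductions apply to both theorems. Each involves finitely many polynomials, so it only decreases $\delta$.
\begin{itemize}
\item We may exclude $\mathrm U(N)$. Passing from $\mathrm{SU}(N)$ to $\mathrm U(N)$ multiplies each $\pi(U_i)$ by a phase. Such phases do not change the distribution of $\mathbf u$, and we can use a finite net of them.
\item The upper bounds $\|\pi(y)\|\leq\|y\|_\red+\eps$ suffice. By Powers \cite{POW}, some average of conjugates of $y-\tau(y)$ has arbitrarily small reduced norm. So upper bounds control traces, and traces of $(y^*y)^k$ give lower bounds on norms.
\item It suffices to prove $\|\pi(x)\|\leq\|\,|x|\,\|_\red+\eps$ for nonzero $x=x^*$ with $\|x\|_1\leq1$. Indeed, for $x=(y^*y)^k$ with $y$ supported in $\B_q$, \eqref{eq:haa} gives $\|\,|x|\,\|_\red\leq(2kq+1)^{3/2}\|y\|_\red^{2k}$. Take $k$ large.
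\end{itemize}

\subsection{Preliminaries}

The Lie algebra $\g=\bigoplus_{s\leq n}\mathfrak k_s$ carries the Hilbert--Schmidt inner product on each $\mathfrak k_s\subset\mathrm M_N(\C)$. Fix an orthonormal basis $(e_a)$ adapted to this sum. For one factor,
\begin{equation}\label{eq:fierz}
\sum_ae_a^*Ye_a=c_K\Tr(Y)\one+Y',\qquad\|Y'\|\leq\|Y\|,\quad c_K\in\{1,\tfrac12\}.
\end{equation}
For a finite dimensional unitary representation $(\pi,\cV)$, let $T_a=d\pi(e_a)$ and let $T=\sum_ae_a\otimes T_a:\cV\to\g_\C\otimes\cV$. Then $T^*T$ is the Casimir operator. When $\pi$ is irreducible it is a scalar $\kappa_\pi$. It is at most $N$ on $E$, at most $t^2N$ in degree $t$, and at least $cN$ if $\pi$ is nontrivial (see \eqref{eq:weyl}). The adjoint representation of each factor has degree $2$.

A \emph{section} is a smooth map $f:G^r\to\cV\otimes\mathcal K$, where $\mathcal K$ is a Hilbert space with trivial action. We write $\|f(U)\|$ for its pointwise norm and $\|f\|$ for its $L^2$ norm under the Haar measure. The group $\F$ acts unitarily on sections, through multiplication by $\pi(w)$. Let $\partial_{i,a}$ be the derivative along $U_i\mapsto e^{te_a}U_i$. Put $\nabla_i=\sum_ae_a\otimes\partial_{i,a}$, $\nabla=(\nabla_i)_i$ and $\Delta=\sum_{i,a}\partial_{i,a}^2$. Finally, let $\chi_i(w)$ be $1$ if the reduced word $w$ starts with the letter $g_i$, and $0$ otherwise.

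\begin{Lem}[Approximate ping-pong]\label{lem:pp}
Let $\F$ act unitarily by $\pi$ on a pre-Hilbert space, and let $J_1,\dots,J_r$ be symmetric operators on it. Put
$$Z_R(\xi)^2=\sum_{i=1}^r\sum_{w\in\B_R}\big\|(J_i-\chi_i(w))\pi(w)\xi\big\|^2.$$
For $y$ supported in $\B_{R-1}$, one has $\|\pi(y)\xi\|\leq C_rR^2\|y\|_\red\big(\|\xi\|+Z_R(\xi)\big)$.
\end{Lem}

\begin{proof}
Let $\phi(w)=\langle\pi(w)\xi,\xi\rangle$, and let $a$ be the $\ell^2$ norm of $\phi$ on $\B_{2R-2}$. For $y$ supported in $\B_{R-1}$,
\begin{equation}\label{eq:pp}
\|\pi(y)\xi\|^2\leq a\|y^*y\|_2\leq a\|y\|_\red\|y\|_2.
\end{equation}
By \eqref{eq:haa} and duality, $\sum_{v\in\B_{R-1}}|\langle\pi(v)\xi,\eta\rangle|^2\leq aR^{3/2}\|\eta\|^2$ for all $\eta$. If $w=ug_iv$ is reduced, then $\chi_i(u^{-1})=0$ and $\chi_i(g_iv)=1$, and the symmetry of $J_i$ gives
$$\phi(w)=\langle\pi(g_iv)\xi,J_i\pi(u^{-1})\xi\rangle-\langle(J_i-1)\pi(g_iv)\xi,\pi(u^{-1})\xi\rangle.$$
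For fixed $i$ and fixed lengths $|u|,|v|\leq R-1$, the sum of $|\phi(w)|^2$ is therefore at most $4aR^{3/2}Z_R(\xi)^2$. The same holds with $g_i^{-1}$ as middle letter, because $|\phi(w^{-1})|=|\phi(w)|$. Cutting each word at its middle, we get $a^2\leq\|\xi\|^4+16rR^{5/2}aZ_R(\xi)^2$. Solve for $a$ and use \eqref{eq:pp}.
\end{proof}

To build the $J_i$, take a linear map $e\mapsto S(e)$ from $\g$ to skew-adjoint operators on $\cV$, with $\pi(g)S(e)\pi(g)^{-1}=S(\Ad_ge)$. Put $S_a=S(e_a)$ and $S=\sum_ae_a\otimes S_a$. The operators $S^*\nabla_i$ are symmetric on sections. Let $\Lambda_R(U)$ be the best constant in
$$\sum_{w\in\B_{2R}}\|S^*\pi(w)\eta\|^2\leq\Lambda_R(U)\|\eta\|^2,\qquad\eta\in\g_\C\otimes\cV,$$
where $\pi(w)$ acts on $\cV$ only. It does not change when $\cV$ is tensored by $\mathcal K$, and $\Lambda_R\leq|\B_{2R}|\,\|S\|^2$.

\begin{Lem}[Reading the first letter]\label{lem:leibniz}
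For every section $f$,
$$\big(S^*\nabla_i-\chi_i(w)S^*T\big)\pi(w)f=S^*\pi(w)\nabla_if+\mathcal R_{i,w},$$
where $\sum_{w\in\B_R}\|\mathcal R_{i,w}(U)\|^2\leq R^2\Lambda_R(U)\|Tf(U)\|^2$.
\end{Lem}

\begin{proof}
The derivative $\partial_{i,a}\pi(w)$ is the sum of $\pm\pi(u)T_a\pi(v)$ over the reduced factorizations $w=uv$ in which $v$ starts with $g_i$ (sign $+$) or $u$ ends with $g_i^{-1}$ (sign $-$). The term $u=1$ gives $\chi_i(w)S^*T\pi(w)f$. There are at most $R$ other terms. As $\sum_ae_a\otimes e_a$ is $\Ad$-invariant, each has the form
$$\pm S^*\pi(u)T\pi(v)f=\pm\pi(v)S^*\pi(z)Tf,\qquad z=v^{-1}uv\in\B_{2R}\setminus\{1\}.$$
In the Cayley tree, $v^{-1}$ lies on the geodesic from $1$ to $w^{-1}=z^{-1}v^{-1}$. Hence it lies on the ray from $1$ to the attracting end of $z^{-1}$. So each $z$ comes from at most $R$ pairs $(u,v)$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

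\subsection{Step 1: from outliers to slowly varying sections}

\begin{Lem}[The Gibbs section]\label{lem:gibbs}
Let $\pi$ be a representation of dimension $D$ with $T^*T\leq\kappa$. Let $x=x^*$ be supported in $\B_q$, and $X=\pi(x)$. For $a\in\mathbb R$ and $\beta>0$, consider the section
$$\Psi=e^{\beta(X-a)/2}\big(1+\Tr\,e^{\beta(X-a)}\big)^{-1/2}$$
with values in the Hilbert--Schmidt space $\cV\otimes\overline\cV$. Then
\begin{enumerate}
\item $\|\Psi(U)\|\leq1$ and $\|\Psi\|^2\geq\frac12\PP(\lambda_{\max}(X)\geq a)$,
\item $\|\one_{X<a-t}\Psi\|^2\leq De^{-\beta t}$ for $t>0$,
\item $\|\nabla\Psi\|^2\leq\frac14\beta q^2\|x\|_1\kappa\|\Psi\|^2$, and $\|\partial_{i,a'}\Psi(U)\|\leq\beta\|\partial_{i,a'}X(U)\|$ for all $i,a'$.
\end{enumerate}
\end{Lem}

\begin{proof}
Only (3) needs an argument. Let $F=\log(1+\Tr\,e^{\beta(X-a)})$ and $Y=(\beta(X-a)\oplus0)-F$ on $\cV\oplus\C$. Then $\Tr\,e^Y=1$ and $\Psi$ is a block of $e^{Y/2}$. Let $\partial$ be one of the derivatives. In an eigenbasis of $Y$,
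$$4\|\partial e^{Y/2}\|_2^2=4\sum_{j,k}|(\partial Y)_{jk}|^2\Big(\frac{e^{y_j/2}-e^{y_k/2}}{y_j-y_k}\Big)^2\leq\sum_{j,k}|(\partial Y)_{jk}|^2\frac{e^{y_j}-e^{y_k}}{y_j-y_k},$$
by the Cauchy--Schwarz inequality on $[y_k,y_j]$. The last sum is at most $\|\partial Y\|^2\leq4\beta^2\|\partial X\|^2$. It also equals $-\Tr(e^Y\partial^2Y)$, because $\partial^2\Tr\,e^Y=0$. Summing over the derivatives, we obtain
$$4\|\nabla\Psi(U)\|^2\leq\Delta F(U)+\beta\|\Delta X(U)\|\,\|\Psi(U)\|^2.$$
Now $\int\Delta F=0$, and $\|\Delta\pi(w)\|\leq|w|^2\kappa$ by the Leibniz rule.
\end{proof}

\subsection{Step 2: from slowly varying sections to representations of small degree}

For $\mathrm{SU}(N)$, $n=1$ and a fixed polynomial, bounds of the following kind are known \cite{MS,CGV}. We need them for many factors and for polynomials of growing degree. In this subsection, constants depend only on $r$.

\begin{Prop}\label{prop:base}
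There is $C_0$ such that the following holds for each small $\gamma>0$, for $N$ large and $n\leq\exp(N^\gamma)$. Outside an event $\mathcal B$ of probability at most $\exp(-N^\gamma)$,
$$\|\pi(y)\|\leq e^{C_0\gamma R}\|y\|_\red$$
for all nontrivial irreducible $\pi$ of degree at most $N^\gamma$, all $1\leq R\leq\gamma\log N$ and all $y$ supported in $\B_R$.
\end{Prop}

\begin{proof}
We first estimate traces in one factor. The function $\Tr\,w$ on $K_N^r$ is $|w|\sqrt N$-Lipschitz, and the Ricci curvature is at least $cN$. So a deviation $t$ from its mean has probability at most $4\exp(-ct^2/|w|^2)$, see \cite{LED}. Let $m_k=\max_{0<|w|\leq k}|\E\,\Tr\,w|$, with $m_0=0$. To bound it, we may assume that $w$ is cyclically reduced and starts with some $g_i$. Expand $\E\sum_a\partial_{i,a}\Tr(e_a^*w)=0$ using \eqref{eq:fierz}. The first letter contributes $(c_KN+O(1))\E\,\Tr\,w$. Any other letter contributes zero or $\pm c_K\E[\Tr\,u\,\Tr\,v]+O(N)$, with $u,v\neq1$. Thus
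$$m_k\leq Ck\big(1+(m_{k-1}^2+k^2)/N\big),$$
and $m_k\leq C'k$ for $k\leq N^{1/4}$.

Let $R_0=\lfloor c_0\log N\rfloor$, where $c_0$ is so small that $|\B_{4R_0}|\leq N^{1/4}$. Outside an event $\mathcal B_0$ of probability at most $e^{-\sqrt N}$, we have $|\Tr\,w|\leq\sqrt N$ for all $w\in\B_{4R_0}\setminus\{1\}$, in all $n$ factors. Take $S=T$. The constant $\Lambda_{R_0}$ is the norm of the Gram matrix $(T^*\pi(ww'^{-1})T)_{w,w'}$. By \eqref{eq:fierz}, it is at most $2N$ outside $\mathcal B_0$ when $\cV=E$. The triangle inequality over the legs then gives $\Lambda_{R_0}\leq2Nt^2$ in degree $t$.

Let $L=\lceil2\gamma\log N\rceil$. It is enough to prove $\|\pi(x)\|\leq e^{C\gamma L}\|x\|_\red$ for self-adjoint $x$ supported in $\B_L$, since we can then take $x=(y^*y)^{\lfloor L/2R\rfloor}$. At the cost of a factor $2$, it is enough to bound $\lambda_{\max}(\pi(x))$ for $x$ in a symmetric $\frac12$-net of the unit ball for $\|\cdot\|_\red$. Such $x$ satisfy $\|x\|_1\leq N^{C\gamma}$. Choose $\ell=N^{C_1\gamma}\geq2N^\gamma$ so that the number of pairs $(\pi,x)$, and all the dimensions, are at most $e^{\ell/2}$.

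Suppose that $\PP(\lambda_{\max}(\pi(x))\geq\theta+1)\geq e^{-\ell}$ for some pair and some $\theta>0$. Lemma \ref{lem:gibbs} with $a=\theta+1$ and $\beta=3\ell$ gives a section with
$$\|\Psi\|^2\geq e^{-\ell}/2,\qquad\|\one_{X\geq\theta}\Psi\|\geq\|\Psi\|/2,\qquad\|\nabla\Psi\|^2\leq N^{C\gamma}\kappa_\pi\|\Psi\|^2.$$
Put $J_i=\kappa_\pi^{-1}T^*\nabla_i$. By Lemma \ref{lem:leibniz},
$$Z_{R_0}(\Psi)^2\leq2\kappa_\pi^{-2}\int\Lambda_{R_0}(U)\big(\|\nabla\Psi(U)\|^2+rR_0^2\kappa_\pi\|\Psi(U)\|^2\big)dU\leq N^{C\gamma}\|\Psi\|^2.$$
Here we used $\kappa_\pi\geq cN$, and the fact that $\mathcal B_0$ contributes at most $N^Ce^{-\sqrt N}\leq\|\Psi\|^2$ by the pointwise bounds of Lemma \ref{lem:gibbs}. Apply Lemma \ref{lem:pp} to $x^k$ with $k=\lfloor(R_0-1)/L\rfloor$. We get $\theta^k\leq N^{C\gamma}$, so $\theta\leq e^{C'\gamma L}$. For larger $\theta$, each pair therefore fails with probability less than $e^{-\ell}$. A union bound ends the proof.
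\end{proof}

\subsection{Step 3: from a representation to two groups of its legs}

\begin{Lem}[Two subsystems]\label{lem:halves}
Let $\xi\in\mathcal H_1\otimes\mathcal H_2\otimes\mathcal H_3$ have reduced densities $\varrho_1,\varrho_2$ on the first two factors. For unitaries $v_j$ on $\mathcal H_j$,
$$|\langle(v_1\otimes v_2\otimes v_3)\xi,\xi\rangle|\leq\frac12\sum_{j=1,2}\Tr\big(v_j\varrho_j^{1/2}v_j^*\varrho_j^{1/2}\big).$$
\end{Lem}

\begin{proof}
Let $\xi=\sum_ks_kf_k\otimes f_k'$ be the Schmidt decomposition between $\mathcal H_1$ and $\mathcal H_2\otimes\mathcal H_3$, and let $v=v_2\otimes v_3$. The left hand side is at most
$$\frac12\sum_{k,l}s_ks_l\big(|\langle v_1f_k,f_l\rangle|^2+|\langle vf_k',f_l'\rangle|^2\big)=\frac12\Tr\big(v_1\varrho_1^{1/2}v_1^*\varrho_1^{1/2}\big)+\frac12\Tr\big(v\varrho_{23}^{1/2}v^*\varrho_{23}^{1/2}\big).$$
The quantity $\Tr(\varrho^{1/2}\varrho'^{1/2})$ can only increase under a partial trace \cite{UHL}.
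\end{proof}

\begin{Def}\label{def:split}
An {\bf $(A,M,\ell)$-splitting} of an irreducible representation $(\pi,V_\pi)$ of $G$ is an isometric embedding of representations $V_\pi\subset\cV=H_1\otimes H_2\otimes H_3$ with the following property. For $j=1,2$, write the generators on $\cV$ as $T_a=T_a^{(j)}+T_a'$, where $T_a^{(j)}$ is the generator on $H_j$. There are a $G$-invariant projection $p$ on $H_j$ and numbers $b,\omega>0$ such that $S_a=pT_a^{(j)}$ and $\Omega=S^*T$ satisfy
\begin{enumerate}
\item[(S1)] $M^AN\leq b$, $\ \|S\|^2\leq b$ and $b\kappa_\pi\leq M^7\omega^2$,
\item[(S2)] $\|\one_{\Omega\notin[\omega,4\omega]}v\|\leq M^{-2}\|v\|$ for $v\in V_\pi$,
\item[(S3)] $\sum_{e_a\in\mathfrak k_s}S_a^*S_a\leq M^{-A}bN^2/\ell$ for each $s\leq n$,
\item[(S4)] $\big\|\sum_a\ad(e_a)\otimes T_a'\big\|\leq M^{-A}\ell^{-1/2}\min(\omega,\kappa_\pi)$.
\end{enumerate}
\end{Def}

\noindent The operator $\Omega=S^*S+\sum_aS_a^*T_a'$ is self-adjoint. It commutes with $G$, hence with $T^*T$. The next proposition is the inductive step for both theorems.

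\begin{Prop}\label{prop:step}
Let $x=x^*\neq0$ with $\|x\|_1\leq1$, and let $\theta>\|x\|_\red$. There are $A,M_0,\gamma_0>0$ such that the following holds in the setting of Proposition \ref{prop:base}, with $\gamma\leq\gamma_0$, $M_0\leq M\leq N^{\gamma/A}$ and $\ell\geq1$.

Let $\cS$ be a set of nontrivial irreducible representations of total dimension at most $e^\ell$, whose Casimir values lie in an interval $[\kappa/2,\kappa]$. Assume that each has an $(A,M,\ell)$-splitting. Let $\cS'$ be a finite set containing the nontrivial irreducible components of all the corresponding $H_j\otimes\overline{H_j}$, $j=1,2$. Then, for $a\geq\theta$,
$$\PP\big(\|x\|_\cS>a+3/M\big)\leq M^A\Big(\PP\big(\|\,|x|\,\|_{\cS'}>a\big)+e^{-N^\gamma}+e^{-\ell}\Big).$$
\end{Prop}

\begin{proof}
Implicit constants depend only on $r,x,\theta$, and $M_0$ is chosen last. Let $x$ be supported in $\B_q$, and put $\theta'=(\theta+\|x\|_\red)/2$. Let $k$ be the least integer with $(\|x\|_\red/\theta')^k\leq M^{-20}$, and let $R=qk+1\lesssim\log M$. Fix $A\geq100$ and $\gamma_0$ so that
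\begin{equation}\label{eq:choice}
|\B_{2R}|\leq M^{A/100},\qquad2R\leq A\log M,\qquad e^{4C_0\gamma_0R}\leq M^{1/2}.
\end{equation}
Let $\mathcal E=\mathcal B\cup\{\|\,|x|\,\|_{\cS'}>a\}$. We write $X$ for the image of $x$ in whichever representation is being considered. Suppose that the conclusion fails. Then $a\leq1$ and, after possibly changing the sign of $x$, the direct sum of $\cS$ satisfies
\begin{equation}\label{eq:absurd}
\PP\big(\lambda_{\max}(X)\geq a+3/M\big)\geq\tfrac12M^A\big(\PP(\mathcal E)+e^{-\ell}\big).
\end{equation}

\smallskip\noindent\emph{(a) A smoothed outlier.} Let $\varphi$ be the square root of the kernel of $e^{\sigma\Delta}$ on $G^r$, where $\sigma=M^{-4}/\kappa$. It is smooth, positive, central and symmetric, and it is a product over the simple factors. So the functions $\partial_{i,a}\varphi$ are orthogonal and have equal norms. By the Li--Yau inequality \cite{LY}, the heat kernel of $K_N$ at time $\sigma$ has Fisher information at most $\dim K_N/(2\sigma)$. Hence
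\begin{equation}\label{eq:LY}
\|\partial_{i,a}\varphi\|_2^2\leq1/(8\sigma).
\end{equation}
For a section $f$, define sections with one more tensor factor $L^2(G^r)$ by
$$(W_1f)(U,B)=\varphi(B)f(BU),\qquad(W_2f)(U,B)=\varphi(B)f(UB).$$
The maps $W_1,W_2$ are commuting isometries. For $\pi\in\cS$ and a unit vector $v\in V_\pi$, one has $\int\varphi(B)^2\|\pi(B_i)v-v\|^2dB=2(1-e^{-\sigma\kappa_\pi})\leq2M^{-4}$. Replacing the letters of a word one at a time, we get
\begin{equation}\label{eq:XW}
\|XW_j-W_jX\|\lesssim M^{-2}\quad\text{on sections with values in }V_\pi\otimes\mathcal K.
\end{equation}

Apply Lemma \ref{lem:gibbs} to the direct sum of $\cS$, with threshold $a+3/M$ and $\beta=2M\ell$. The resulting section and its images under the $W_j$ have pointwise norm at most $1$. By \eqref{eq:absurd}, it satisfies
\begin{equation}\label{eq:Psi}
\frac{\|\nabla\Psi\|^2}{M\ell\kappa}+M^A\Big(\|\one_{X<a+2/M}\Psi\|^2+\|\one_{\mathcal E}W_1\Psi\|^2+\|\one_{\mathcal E}W_2\Psi\|^2+\|\one_{\mathcal E}W_1W_2\Psi\|^2\Big)\lesssim\|\Psi\|^2.
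\end{equation}
Both sides are sums over $\pi\in\cS$, so \eqref{eq:Psi} holds for one of the blocks. From now on $\Psi$ is this block, normalized by $\|\Psi\|=1$. We embed $V_\pi$ in $\cV$, and keep the letter $\pi$ for the action on $\cV$.

\smallskip\noindent\emph{(b) One group of legs is partly invariant.} Let $\widetilde\Psi=W_1W_2\Psi$. For $j=1,2$, let $\mathcal H_j$ be the tensor product of $H_j$ with the copy of $L^2(G^r)$ created by $W_j$. The group $G$ acts on $\mathcal H_j$ through $H_j$ only. Let $\varrho_j(U)$ be the reduced density of $\widetilde\Psi(U)$ on $\mathcal H_j$, and put
$$z_j(U)=\int_Gg\,\varrho_j(U)^{1/2}g^{-1}dg,\qquad\alpha_j=\int\|z_j(U)\|_2^2\,dU.$$
The Hilbert--Schmidt operators on $\mathcal H_j$ form a multiple of $H_j\otimes\overline{H_j}$, and $z_j$ is the invariant component of $\varrho_j^{1/2}$. For $U\notin\mathcal E$, Lemma \ref{lem:halves} applied to each word of $x$ therefore gives
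$$\langle X\widetilde\Psi(U),\widetilde\Psi(U)\rangle\leq a\|\widetilde\Psi(U)\|^2+\tfrac12\big(\|z_1(U)\|_2^2+\|z_2(U)\|_2^2\big).$$
On the other hand, $\langle X\widetilde\Psi,\widetilde\Psi\rangle\geq a+2/M-O(M^{-2})$ by \eqref{eq:XW} and \eqref{eq:Psi}. Hence $\max(\alpha_1,\alpha_2)\geq1/M$.

We shall reach a contradiction by showing that $\alpha_1\lesssim M^{-2}$. The bound on $\alpha_2$ follows in the same way, after the substitutions $U\mapsto U^{-1}$ and $g_i\mapsto g_i^{-1}$, which exchange left and right. So let $S,\Omega,b,\omega$ be the data for $j=1$. By Proposition \ref{prop:bessel} of the appendix, Proposition \ref{prop:base} for the adjoint representations, \eqref{eq:haa}, \eqref{eq:choice} and (S1), we have $\Lambda_R\leq Mb$ outside $\mathcal B$. On $\mathcal B$ we have $\Lambda_R\leq M^{A/100}b$. With \eqref{eq:Psi}, this yields
\begin{equation}\label{eq:Lambda}
\int\Lambda_R(U)\|W_2\Psi(U)\|^2dU\lesssim Mb.
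\end{equation}

\smallskip\noindent\emph{(c) A test section.} View $\widetilde\Psi(U)$ as a Hilbert--Schmidt operator with values in $\mathcal H_1$. Write its polar decomposition as $\varrho_1^{1/2}v$, and define the measurable map $\Xi(U)=z_1v$. Then $\langle\widetilde\Psi,\Xi\rangle=\alpha_1$. By Kadison's inequality, $\Xi\Xi^*\leq z_1^2\leq\int g\varrho_1g^{-1}dg$. So for every closed operator $Y$ on $\mathcal H_1$,
\begin{equation}\label{eq:dom}
\|Y\Xi(U)\|^2\leq\int_G\|Yg\widetilde\Psi(U)\|^2dg,
\end{equation}
where $g$ acts on $H_1$ only. If $Y$ acts only on the variable $B$ of $\mathcal H_1$, the right hand side is $\|Y\widetilde\Psi(U)\|^2$. In particular, all derivatives of $\Xi$ in $B$ are square integrable, and $\|\Xi(U,B)\|\leq\varphi(B)\|W_2\Psi(BU)\|$ almost everywhere. Put
$$\xi(U)=(W_1^*\Xi)(U)=\int\varphi(B)\,\Xi(B^{-1}U,B)\,dB.$$
Then $\alpha_1=\langle W_2\Psi,\xi\rangle$ and $\|\xi(U)\|\leq\|W_2\Psi(U)\|$.

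Let $D_{i,a}=\varphi\,\partial_{i,a}\,\varphi^{-1}$ act on the variable $B$, so that $D_{i,a}W_1=W_1\partial_{i,a}$. Taking $B^{-1}U$ as the integration variable, we see that $\xi$ is smooth and that $\nabla\xi=\eta'+\eta''$, where
$$\eta'_{i,a}=W_1^*D_{i,a}\Xi,\qquad\eta''_{i,a}(U)=2\int\partial_{i,a}\varphi(B)\,\Xi(B^{-1}U,B)\,dB.$$
Bessel's inequality with \eqref{eq:LY}, and \eqref{eq:dom}, give
\begin{equation}\label{eq:eta}
\|\eta''(U)\|^2\lesssim M^4\kappa\|W_2\Psi(U)\|^2,\qquad\|\eta'\|^2\leq\sum_{i,a}\|D_{i,a}\widetilde\Psi\|^2=\|\nabla\Psi\|^2\lesssim M\ell\kappa.
\end{equation}

The term $\eta'$ may be large, but invariance makes it almost orthogonal to the range of $\pi(w)^{-1}S$. Indeed, fix $i$ and $w$. By equivariance, $S^*\pi(w)\eta_i'=\pi(w)W_1^*(Y\Xi)$, where $Y=Y(U)$ is the operator on $\mathcal H_1$ given by
$$Y=\sum_aS\big(\Ad_{w(BU)}^{-1}e_a\big)^*D_{i,a}.$$
For $e_a\in\mathfrak k_s$, Schur orthogonality gives
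$$\int_GS(\Ad_ge_a)S(\Ad_ge_{a'})^*dg=\frac{\delta_{aa'}}{\dim K_N}\sum_{e_c\in\mathfrak k_s}S_c^*S_c.$$
Insert this in \eqref{eq:dom}, integrating first over $g$ for fixed $B$. By (S3) and \eqref{eq:eta},
\begin{equation}\label{eq:twirl}
\|S^*\pi(w)\eta_i'\|^2\lesssim M^{-A}b\,\ell^{-1}\|\nabla\Psi\|^2\lesssim M^{1-A}b\kappa.
\end{equation}

\smallskip\noindent\emph{(d) Ping-pong.} Fix a smooth real function $h_0$ supported in $[1/2,5]$ and equal to $t^{-1/2}$ on $[1,4]$. Put
$$h=h_0(\Omega/\omega)\,h_0(T^*T/\kappa_\pi),\qquad\zeta=(\Omega/\omega)^{1/2}h\xi.$$
The operator $h$ commutes with $\pi(w)$ and with $\nabla$. The relations $[S_a,S_c]=S([e_a,e_c])$ give
$$S\Omega-(1\otimes\Omega)S=\tfrac12\big(S\,T^*T-(1\otimes T^*T)S\big)=-\Big(\sum_a\ad(e_a)\otimes T_a'\Big)S.$$
Writing $h_0$ as a Fourier integral and using (S4), we get $\|Sh-(1\otimes h)S\|\lesssim M^{-A}(b/\ell)^{1/2}$. So \eqref{eq:eta} and \eqref{eq:twirl} imply
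\begin{equation}\label{eq:etah}
\|S^*\pi(w)h\eta_i'\|^2\lesssim M^{1-A}b\kappa.
\end{equation}

Let $\Omega^{-1/2}$ be defined on the spectral subspace $\{\omega/2\leq\Omega\leq5\omega\}$, and be zero on its complement. On sections with values in this subspace, the operators $J_i=\Omega^{-1/2}S^*\nabla_i\Omega^{-1/2}$ are symmetric, and
$$(J_i-\chi_i(w))\pi(w)\zeta=\omega^{-1/2}\Omega^{-1/2}\big(S^*\nabla_i-\chi_i(w)\Omega\big)\pi(w)h\xi.$$
Apply Lemma \ref{lem:leibniz} to $f=h\xi$. It satisfies $\nabla f=h\eta'+h\eta''$ and $\|Tf(U)\|^2\lesssim\kappa\|W_2\Psi(U)\|^2$. We bound the $\eta'$ term by \eqref{eq:etah}, and the $\eta''$ term and the remainder by \eqref{eq:eta} and \eqref{eq:Lambda}. With (S1), the result is
$$Z_R(\zeta)^2\lesssim\frac{b\kappa}{\omega^2}\big(|\B_R|M^{1-A}+M^5+R^2M\big)\lesssim M^{12}.$$
Let $Q=\one_{X\geq\theta'}$. Lemma \ref{lem:pp} applied to $x^k$ gives
$$\|Q\zeta\|\leq\theta'^{-k}\|X^k\zeta\|\lesssim R^2M^{-14}\lesssim M^{-2}.$$
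The standard bound for Sylvester's equation \cite[Section VII.2]{BHA} shows that the norm of $(1-Q)W_2\one_{X\geq\theta}$ is at most $\|XW_2-W_2X\|/(\theta-\theta')$. Hence $\|(1-Q)W_2\Psi\|\lesssim M^{-2}$, by \eqref{eq:XW} and \eqref{eq:Psi}. Finally, by (S2), the operator $(\Omega/\omega)^{1/2}h$ differs from the identity by $O(M^{-2})$ on $V_\pi$. Therefore
$$\alpha_1=\langle W_2\Psi,\xi\rangle=\langle W_2\Psi,\zeta\rangle+O(M^{-2})=\langle W_2\Psi,Q\zeta\rangle+O(M^{-2})=O(M^{-2}).$$
This is the required contradiction.
\end{proof}

\subsection{Step 4: application to tensor products}\label{sec:step4}

We may assume $d\geq2$. Fix $x$ as in the third reduction, and let $\theta=\|\,|x|\,\|_\red+\eps/2$. Take constants in Proposition \ref{prop:step} that are valid for both $x$ and $|x|$. Take $\gamma\leq\gamma_0$ so small that Proposition \ref{prop:base} bounds the norms of both elements by $\theta$. Let $\delta$ be much smaller than $\gamma/A$, and put $M=N^{2\delta}$.

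Let $\cS_k$ be the set of representations in the theorem that have at most $2^k$ nontrivial factors. Its total dimension is at most $e^\ell$, where $\ell=2^kM$. Let $k_0$ be the largest integer with $2^{k_0}d\leq N^\gamma$. Proposition \ref{prop:base} covers $\cS_{k_0}$.

Let $k>k_0$ and $\pi\in\cS_k\setminus\cS_{k-1}$. Embed each nontrivial factor $\pi_s$ in some $E^{\otimes t}$ with $t\leq d$. For each leg $l$, the operator $\Omega_l=\sum_ae_a^{(l)*}T_a$ is self-adjoint and commutes with $K_N$. These operators add up to $\kappa_{\pi_s}$ on $V_{\pi_s}$. So one of them has an eigenspace that is not orthogonal to $V_{\pi_s}$, with eigenvalue at least $cN/d$. By Schur's lemma we may embed $V_{\pi_s}$ in this eigenspace. We call the corresponding leg marked.

Let $m=2^{k-2}\geq N^\gamma/4d$. Let $H_1$ and $H_2$ consist of two disjoint sets of $m$ marked legs, and let $H_3$ consist of all other legs. Take $p=1$ and $b=mN$. Then $\Omega$ acts on $V_\pi$ as a scalar $\omega$. Up to constants depending on $d$,
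$$\omega\gtrsim mN,\qquad\kappa_\pi\asymp mN,\qquad\sum_{e_a\in\mathfrak k_s}S_a^*S_a\leq N,\qquad\Big\|\sum_a\ad(e_a)\otimes T_a'\Big\|\lesssim N.$$
The last operator is a direct sum over $s$, and each summand is bounded by the Cauchy--Schwarz inequality. As $\ell=4mM$, conditions (S1)--(S4) hold for large $N$.

Put $a_k=\theta+3(k-k_0)/M$, and let $p_k$ be the probability that $\|x\|_{\cS_k}$ or $\|\,|x|\,\|_{\cS_k}$ exceeds $a_k$. Divide $\cS_k\setminus\cS_{k-1}$ into a bounded number of classes according to $\kappa_\pi$, and apply Proposition \ref{prop:step} with $\cS'=\cS_{k-1}$. We get
$$p_{k_0}\leq e^{-N^\gamma},\qquad p_k\leq CM^A\big(p_{k-1}+e^{-N^\gamma/d}\big).$$
All representations are reached for some $k\leq\max(k_0,2N^\delta)$, that is, after at most $2N^\delta$ steps. At that point $a_k\leq\theta+6N^{-\delta}$ and $p_k\leq\exp(-N^\delta)$. This proves Theorem \ref{MainTh}.\qed

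\section{Proof of Theorem \ref{thm:large}}\label{sec:large}

\noindent Here $n=1$. The induction is the same, and we only have to construct the splittings. We use standard highest weight theory \cite{FH}.

Write highest weights $\nu=(\nu_i)$ in the usual coordinates, normalized for $\mathrm{SU}(N)$ so that $\nu_{\lceil N/2\rceil}=0$. Put $t=\sum|\nu_i|$. If the $\nu_i$ are integers, then $V_\nu\subset E^{\otimes t}$. For each $i$, at least $cN$ positive roots $\alpha$ involve the index $i$ and satisfy $\langle\nu,\alpha\rangle\geq c|\nu_i|$. A root involves at most two indices. Moreover $\langle\rho,\alpha\rangle\leq CN$, where $\rho$ is half the sum of the positive roots, and $\langle\nu,\nu\rangle\geq c\sum\nu_i^2$. The formula $\kappa_\nu=\langle\nu,\nu+2\rho\rangle$ and Weyl's dimension formula thus give
\begin{equation}\label{eq:weyl}
\kappa_\nu\gtrsim\sum_i\big(\nu_i^2+N|\nu_i|\big),\qquad\log\dim V_\nu\gtrsim\sum_i\min(|\nu_i|,N).
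\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:t2}
Nt^2/\kappa_\nu\lesssim\log\dim V_\nu.
\end{equation}
The matrix coefficients of an irreducible representation of degree at most $u$ are polynomials of degree at most $u$ in $2N^2$ real variables. Its dimension $D$ therefore satisfies
\begin{equation}\label{eq:dimdeg}
\log D\leq\log\tbinom{2N^2+u}{u}\leq u\log\big(e+2eN^2/u\big).
\end{equation}
Finally, let $\varsigma$ be $E$ or the adjoint representation. Let $T'$ be the generator of a representation whose weights have coordinates $O(t+1)$. Then
\begin{equation}\label{eq:pair}
\Big\|\sum_ad\varsigma(e_a)\otimes T_a'\Big\|\lesssim t+N.
\end{equation}
Indeed, on $\varsigma\otimes V_\lambda$ the eigenvalues are $\frac12(\kappa_\lambda+\kappa_\varsigma-\kappa_{\lambda'})$, where $\lambda'-\lambda$ is a weight of $\varsigma$.

Fix $x,\theta,A,\gamma$ as in Section \ref{sec:step4}. Now let $\cS_k$ be the set of nontrivial irreducible representations of dimension at most $\exp(2^k)$. A compact simple Lie group has at most $D$ irreducible representations of dimension at most $D$, by \cite{GLM}. So $\cS_k$ has total dimension at most $e^\ell$, where $\ell=2^{k+1}$. By \eqref{eq:weyl}, Proposition \ref{prop:base} covers $\cS_{k_0}$ for some $k_0$ with $2^{k_0}\asymp N^\gamma$. For $k>k_0$ with $2^k\leq2\delta N^2$, put
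$$\epsilon_k=\frac\ell{N^2}+\frac1\ell,\qquad M=M_k=\epsilon_k^{-\mu},\qquad m=\lfloor\ell/M\rfloor,$$
where $\mu=\gamma/(10A)$. Then $M\leq N^{\gamma/A}$, and $M$ is as large as we wish when $\delta$ is small and $N$ is large. Also $\log(N^2/\ell)=O_{\gamma,\mu}(\log M)$. By \eqref{eq:dimdeg}, every nontrivial irreducible representation of degree at most $2m$ thus belongs to $\cS_{k-1}$.

\begin{Lem}
Every $\pi\in\cS_k\setminus\cS_{k-1}$ has an $(A,M,\ell)$-splitting with $H_1=H_2=E^{\otimes m}$.
\end{Lem}

\begin{proof}
If the highest weight $\lambda$ of $\pi$ has integer coordinates, let $\nu=\lambda$ and let $\Sigma$ be trivial. Otherwise $K_N=\mathrm{Spin}(N)$. Then let $\nu=\lambda+(\frac12,\dots,\frac12)$, and let $\Sigma$ be dual to the spin representation of highest weight $(\frac12,\dots,\frac12)$. In that case $\lambda$ is the sum of a dominant weight and a spin weight. So in both cases
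$$V_\pi\subset V_\nu\otimes\Sigma\subset E^{\otimes t}\otimes\Sigma=:\cV,\qquad\dim\pi\leq\dim V_\nu\leq(\dim\pi)^2,\qquad\kappa_\Sigma\leq\kappa_\pi\leq\kappa_\nu\leq4\kappa_\pi.$$
In particular $t>2m$, since $\pi\notin\cS_{k-1}$. The operators $\Omega_l=\sum_ae_a^{(l)*}T_a$, $1\leq l\leq t$, add up on $V_\pi$ to the scalar $\omega_0=\frac12(\kappa_\pi+\kappa_\nu-\kappa_\Sigma)\in[\kappa_\nu/2,\kappa_\nu]$. Put
$$\omega=\frac{m\omega_0}{2t}\leq\kappa_\pi,\qquad b=M^5\Big(mN+\frac{m^2}{t^2}\kappa_\nu\Big).$$
By \eqref{eq:weyl} and \eqref{eq:t2},
\begin{equation}\label{eq:sizes}
\frac{b\kappa_\pi}{\omega^2}\lesssim M^5\Big(\frac{Nt^2}{m\kappa_\nu}+1\Big)\lesssim M^6,\qquad\frac{\sqrt\ell\,(t+N)}\omega\lesssim M\sqrt\ell\Big(\frac1N+\frac1\ell\Big)\lesssim M\sqrt{\epsilon_k}.
\end{equation}
Let $H_1,H_2$ consist of two disjoint sets $I_1,I_2$ of $m$ legs, chosen uniformly at random. Let $p$ be the spectral projection of the Casimir operator of $H_j$ on $[0,b]$. For any choice of the legs, (S1) and (S4) follow from \eqref{eq:pair}, \eqref{eq:sizes} and $m\geq M^A$, and (S3) follows from $\ell/N^2\leq M^{-A}$.

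It remains to check (S2). Sampling without replacement satisfies
$$\E\Big\|\sum_{l\in I_j}z_l-\frac mt\sum_{l\leq t}z_l\Big\|^2\leq m\max_l\|z_l\|^2$$
for vectors $z_l$ in a Hilbert space. Fix a unit vector $v\in V_\pi$. With $z_l=(e_a^{(l)}v)_a$, we find that the Casimir operator of $H_j$ has mean at most $M^{-5}b$ in the state $v$. So $\E\|(1-p)v\|^2\leq M^{-5}$. With $z_l=\Omega_lv$, \eqref{eq:pair} and \eqref{eq:sizes} give
$$\E\Big\|\sum_{l\in I_j}\Omega_lv-2\omega v\Big\|^2\lesssim M^2\epsilon_k\,\omega^2.$$
Now $\Omega$ is the product of the commuting operators $p$ and $\sum_{l\in I_j}\Omega_l$. Hence $\E\|\one_{\Omega\notin[\omega,4\omega]}v\|^2\leq2M^{-5}$. Some choice of $I_1,I_2$ therefore satisfies (S2) for $v$ and both values of $j$. By Schur's lemma, it does so for all $v\in V_\pi$.
\end{proof}

The coordinates of the highest weight of $\pi$ are $O(\dim\pi)$. So the Casimir values in $\cS_k$ fall into at most $N^3$ dyadic classes. Put $a_k=\theta+3\sum_{k_0<j\leq k}M_j^{-1}$, and define $p_k$ as in Section \ref{sec:step4}. Proposition \ref{prop:step} gives
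$$p_k\leq N^5\big(p_{k-1}+e^{-cN^\gamma}\big).$$
There are $O(\log N)$ steps, so the last $p_k$ is at most $\exp(-N^\delta)$. Summing two geometric series, we get $a_k\leq\theta+C(\delta^\mu+N^{-\gamma\mu})$, with $C$ independent of $\delta$ and $N$. This is at most $\theta+\eps/2$ when $\delta$ is small and $N$ is large. Theorem \ref{thm:large} follows.\qed

\section{Proof of Corollary \ref{cor:exp}}\label{sec:cor}

\noindent Under conjugation by $\mathrm U(N)^n$, the traceless matrices decompose as a direct sum indexed by the nonempty sets of blocks. Each summand is the tensor product of the adjoint representations of these blocks. The first assertion is thus Theorem \ref{MainTh} with $d=2$, combined with Kesten's formula $\|\sum_i(u_i+u_i^*)\|=2\sqrt{2r-1}$.

For the second, fix a unit vector $v\in\C^N$. For a given block $s$, the event that $|\langle U_{i,s}v,v\rangle|^2\geq1-\eps/2$ for all $i$ has probability $(\eps/2)^{r(N-1)}$. If $C>r\log(2/\eps)$, it occurs for some $s$ with probability tending to one. Let $Y$ be $vv^*-\one/N$ on this block and the identity on the others. It is traceless, and
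$$\frac{\langle\Phi(Y),Y\rangle}{\|Y\|_2^2}\geq\frac{1-\eps/2-1/N}{1-1/N}\geq1-\eps.\qed$$

\section{Appendix: a Bessel inequality from almost commuting matrices}

\noindent The following estimate was used in Step 3. It controls $\Lambda_R$ in any large representation by the adjoint representation alone.

\begin{Prop}\label{prop:bessel}
Assume that the equivariant map $e\mapsto S(e)$ is a representation of $\g$, and that $\|S\|^2\leq b$. Then, for every $U$,
$$\Lambda_R(U)\leq b\Big(\sup_y\|\Ad(y)\|^2+C|\B_{2R}|^4(N/b)^{1/4}\Big),$$
where $y$ runs over the elements supported in $\B_{2R}$ with $\|y\|_2=1$, and $C$ is absolute.
\end{Prop}

\begin{proof}
For $Y\in\mathrm{End}(\g_\C)$ put $\Gamma(Y)=b^{-1}S^*(Y\otimes1)S$. This is a completely positive contraction. By equivariance, $S^*\pi(w)=\pi(w)S^*(\Ad(w)^{-1}\otimes1)$. So $\Lambda_R/b$ is the top eigenvalue $\lambda$ of the matrix
$$\mathbf G=\big(\Gamma(\Ad(w^{-1}w'))\big)_{w,w'\in\B_{2R}}.$$
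For any state $\psi$ on $\mathrm{End}(\cV)$, the scalar matrix $(\mathrm{id}\otimes\psi)(\mathbf G)$ is at most $\sup_y\|\Ad(y)\|^2$. We show that one such matrix almost has $\lambda$ as an eigenvalue.

We have $[S_a,\Gamma(Y)]=\Gamma([\ad(e_a),Y])$ and $\sum_a\ad(e_a)^*\ad(e_a)\leq4N$. Hence $\|S\Gamma(Y)-(1\otimes\Gamma(Y))S\|\leq4\sqrt N\|Y\|$. For contractions $Y,Y'$, both products of $\Gamma(Y)$ and $\Gamma(Y')$ are therefore within $4\sqrt{N/b}$ of $b^{-1}S^*(Y'\otimes\Gamma(Y))S$. Taking real and imaginary parts of the entries, we can write
$$\mathbf G=\sum_{j\leq p}F_j\otimes A_j,\qquad p=|\B_{2R}|^2,$$
where the $F_j$ and $A_j$ are self-adjoint contractions and $\|[A_j,A_k]\|\leq\epsilon:=8\sqrt{N/b}$.

Let $f^2$ be the centered Gaussian density on $\mathbb R^p$ with covariance $\epsilon^{-1}\one$. For $y\in\mathbb R^p$ put
$$L(y)=(2\pi)^{-p/2}\int f(s)\,e^{i\sum_js_j(A_j-y_j)}ds.$$
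By Duhamel's formula, $[A_j,e^{is\cdot A}]$ and $(-i\partial_{s_j}-A_j)e^{is\cdot A}$ have norm at most $\epsilon\|s\|_1$. Also $\|\partial_jf\|_2^2=\epsilon/4$. For a unit vector $\xi$, Plancherel's theorem gives $\int\|L(y)\xi\|^2dy=1$ and
$$\int\Big(\|[A_j,L(y)]\xi\|^2+\|(A_j-y_j)L(y)\xi\|^2\Big)dy\leq Cp^2\epsilon.$$
Take $\xi$ with $\mathbf G\xi=\lambda\xi$. Then there is $y$ such that the unit vector $\xi'$ proportional to $L(y)\xi$ satisfies
$$\|(\mathbf G-\lambda)\xi'\|+\sum_j\|(A_j-y_j)\xi'\|\leq Cp^2\sqrt\epsilon.$$
Let $\psi$ be the state on $\mathrm{End}(\cV)$ defined by $\xi'$. Since $|\psi(A_j)-y_j|\leq\|(A_j-y_j)\xi'\|$, the matrix $\sum_j\psi(A_j)F_j=(\mathrm{id}\otimes\psi)(\mathbf G)$ has an eigenvalue within $C'p^2\sqrt\epsilon$ of $\lambda$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} C. Akemann and P. Ostrand. Computing norms in group $C^*$-algebras. \emph{Amer. J. Math.} 98 (1976).
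\bibitem{AY} H. Araki and S. Yamagami. An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{BHA} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{BC1} C. Bordenave and B. Collins. Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations. arXiv:2012.08759.
\bibitem{BC2} C. Bordenave and B. Collins. Norm of matrix-valued polynomials in random unitaries and permutations. arXiv:2304.05714.
\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel. A new approach to strong convergence. \emph{Ann. of Math.} 203 (2026).
\bibitem{CGV} C.-F. Chen, J. Garza-Vargas and R. van Handel. A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593.
\bibitem{CM} B. Collins and C. Male. The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).
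\bibitem{FH} W. Fulton and J. Harris. \emph{Representation Theory: A First Course}. Springer, 1991.
\bibitem{GJS} A. Gamburd, D. Jakobson and P. Sarnak. Spectra of elements in the group ring of $\mathrm{SU}(2)$. \emph{J. Eur. Math. Soc.} 1 (1999).
\bibitem{GLM} R. Guralnick, M. Larsen and C. Manack. Low degree representations of simple Lie groups. \emph{Proc. Amer. Math. Soc.} 140 (2012).
\bibitem{HAA} U. Haagerup. An example of a non nuclear $C^*$-algebra which has the metric approximation property. \emph{Invent. Math.} 50 (1979).
\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).
\bibitem{HAS} M. Hastings. Random unitaries give quantum expanders. \emph{Phys. Rev. A} 76 (2007).
\bibitem{HH} M. Hastings and A. Harrow. Classical and quantum tensor product expanders. \emph{Quantum Inf. Comput.} 9 (2009).
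\bibitem{KES} H. Kesten. Symmetric random walks on groups. \emph{Trans. Amer. Math. Soc.} 92 (1959).
\bibitem{LED} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.
\bibitem{LY} P. Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986).
\bibitem{MS} M. Magee and M. de la Salle. Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations. arXiv:2409.03626.
\bibitem{POW} R. Powers. Simplicity of the $C^*$-algebra associated with the free group on two generators. \emph{Duke Math. J.} 42 (1975).
\bibitem{UHL} A. Uhlmann. Relative entropy and the Wigner--Yanase--Dyson--Lieb concavity in an interpolation theory. \emph{Comm. Math. Phys.} 54 (1977).
\bibitem{VH} R. van Handel. Strong convergence: a short survey. arXiv:2510.12520.
\bibitem{VOI} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, V. \emph{Invent. Math.} 132 (1998).
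\end{thebibliography}
\end{document}
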